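# Learning Intersections of Halfspaces under Smoothed Distributions: Identification, Estimation, and Polynomial-Time Guarantees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many classification rules combine a few linear tests, yet no polynomial-time algorithm is known to learn even an intersection of two halfspaces. We study the smoothed version of this problem, in which the covariates are an arbitrary unknown sub-Gaussian vector plus Gaussian noise of scale $\tau$. In existing guarantees for this model, the exponent of the dimension grows as the target error $\varepsilon$ decreases. We show that every Boolean function of $k$ halfspaces in $\mathbb R^n$ can be learned from noiseless labels in time $(n/\varepsilon)^{\mathrm{poly}(k/\tau)}$. The time remains polynomial when the data first pass an arbitrary unknown selection rule that retains an inverse-polynomial fraction of the population. The learner needs neither samples from nor a description of the unselected population. Our analysis shows that regression can fail only when a thin slab carries constant mass. A moment restriction then locates the normal of that slab near a subspace of logarithmic dimension.

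**Keywords:** intersection of halfspaces, moment restriction, PAC learning, sample selection, score matching, smoothed analysis

## 1 Introduction

A single halfspace can be learned by linear programming under any covariate distribution. For an intersection of two halfspaces, the best distribution-free algorithm takes time $2^{O(\sqrt n)}$ (Lu 2026). Polynomial-time algorithms rely on special structure, such as symmetry, log-concavity, or a product decomposition.

Smoothed analysis replaces such structure by a small random perturbation of a light-tailed but otherwise arbitrary distribution. Kane et al. (2013) studied functions of halfspaces in this model. Chandrasekaran et al. (2024) obtained running time $n^{\mathrm{poly}(k/(\tau\varepsilon))}$, which is polynomial only at constant accuracy. To our knowledge, it has remained open whether smoothing permits time polynomial in both $n$ and $1/\varepsilon$, even for two halfspaces and noiseless labels. We show that it does, for every fixed $k$ and $\tau$.

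### 1.1 Motivating Example

Suppose an institution approves an application when each of several linear scores clears a threshold. The scores use recorded characteristics, which contain measurement noise. An auditor wants to reproduce the decisions from archived cases.

The archive holds only applications that passed an undocumented screening step. That step may favor borderline cases, and it hides the shape of the applicant population. The auditor therefore has no reference distribution against which to compare the data.

### 1.2 Major Contributions

(a) **Polynomial-time learning under smoothing.** We learn any Boolean function of $k$ halfspaces under any smoothed sub-Gaussian distribution in time $(n/\varepsilon)^{\mathrm{poly}(k/\tau)}$. We assume no margin, independence, symmetry, or log-concavity.

(b) **Identification without a reference distribution.** The distribution may also be reweighted arbitrarily, with density ratio at most $1/\sigma$, at a cost polynomial in $1/\sigma$. We bound the number of directions with large Fisher information without knowing the score of the underlying distribution.

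(c) **Estimation with polynomially many features.** Reweighting can create heavy tails. We confine them to a computable subspace of polylogarithmic dimension and use high-degree features only there.

### 1.3 Related Work

Baum (1990), Blum and Kannan (1997), and Vempala (2010) learn intersections under symmetric, uniform, and log-concave distributions, with restrictions on the thresholds in the first and last cases. Klivans and Servedio (2008) obtain quasi-polynomial time under a margin. Diakonikolas et al. (2025b) obtain polynomial time for two margin halfspaces when the relevant and irrelevant coordinates are independent. Alman et al. (2026) and Lu (2026) give subexponential distribution-free algorithms. The smoothed algorithms of Kane et al. (2013), Chandrasekaran et al. (2024), and Koehler and Wu (2025) tolerate arbitrary label noise, but their polynomial degree grows with $1/\varepsilon$.

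The closest work is that of Diakonikolas et al. (2026a,b). They partition space until the data match the moments of a Gaussian or log-concave reference, and then learn within cells. For distributions that are smooth relative to the standard Gaussian, their time is polynomial in $n$ and quasi-polynomial in $1/(\sigma\varepsilon)$, and label noise is allowed. We follow their plan of localizing and then boosting. For noiseless labels, we obtain polynomial time and allow an unknown reference that need not be log-concave.

Several other ingredients have precedents. Diakonikolas et al. (2025a) used Talagrand's comparison theorem to control sum-of-squares relaxations of sub-Gaussian moments, and Lemma 5 builds on that idea. Our score estimator is denoising score matching (Vincent 2011), written as a penalized adversarial moment criterion (Dikkala et al. 2020). Zahm et al. (2022) use Fisher matrices for dimension reduction, and our dimension count resembles the lemma of Chang (2002). Determinant potentials appear in Blum et al. (1998).

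## 2 Problem Formulation and Challenges

### 2.1 Learning under Smoothed Distributions

The target is
$$f(x)=F(\operatorname{sgn}\ell_1(x),\dots,\operatorname{sgn}\ell_k(x)),$$
where $F:\{\pm1\}^k\to\{\pm1\}$ and the nonconstant affine functions $\ell_i$ on $\mathbb R^n$ are unknown. The learner receives independent pairs $(x,f(x))$ with $x\sim D$. Given $\varepsilon,\delta\in(0,1/2)$, it must return a classifier with error at most $\varepsilon$ under $D$, with probability at least $1-\delta$.

A vector $Y$ is *$K$-sub-Gaussian* if $\mathbb E e^{\langle v,Y-\mathbb EY\rangle}\le e^{K^2|v|^2/2}$ for all $v$.

**Assumption 1.** For known $\tau,\sigma\in(0,1]$ and $q\ge1$, the following conditions hold.

(a) (Smoothing) An unknown distribution $\pi$ is the law of $X_0+\tau Z$, where $X_0$ is $1$-sub-Gaussian and $Z\sim N(0,I_n)$ is independent of $X_0$.

(b) (Selection) $D$ is *$(q,\sigma)$-smooth*: $D(E)\le\sigma^{-1}\pi(E)^{1/q}$ for every event $E$.

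Part (b) is the smoothness notion of Lee et al. (2025). The case $q=1$ says that $dD/d\pi\le1/\sigma$, and $q=\sigma=1$ gives $D=\pi$.

We rescale by $1/\tau$. From now on, $\pi$ is the law of $X_0+Z$, has mean $\mu$, and is $K$-sub-Gaussian with $K=2/\tau$.

A *constant* is a positive number depending only on $(k,\tau,q)$ that, together with its reciprocal, is at most $(2k/\tau)^{O(q)}$. The letter $C$ denotes constants that may change between occurrences. Running time counts real arithmetic operations and Gaussian draws, with spectral decomposition treated as a polynomial-time primitive.

### 2.2 Challenges due to Reweighting

Under $\pi$, constant-degree regression achieves a small constant error. Boosting, however, moves mass toward the decision boundary, where no fixed degree suffices.

**Example 1.** Fix $t$. On a large finite planar grid, an intersection of two halfplanes has no sign representation of degree $t$ (Minsky and Papert 1969). By duality, some distribution on the grid makes the label uncorrelated with all polynomials of degree at most $t$. Replace the grid points by small equal discs and append $n-2$ Gaussian coordinates. The label remains uncorrelated with those polynomials, and the distribution is $(1,\sigma)$-smooth for some $\sigma$ depending only on $t$.

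We could recover the signal by conditioning on a slab around the boundary and rescaling. The difficulty is to find that slab without a reference distribution.

## 3 Local Structure and Identification

Throughout Sections 3 and 4, $P$ is a $(q,e^{-L})$-smooth distribution, where $L\ge2$ is an integer. Set
$$\theta=\frac1{32k},\qquad \kappa=\frac\theta4,\qquad r=\frac{(\kappa/e^2)^q}{\sqrt e}.$$
The proofs for this section are in Appendix A.

### 3.1 Cells and Local Coordinates

A *cell of depth $j$* and its matrix are
$$\mathcal C=\{x:|\langle a_i,x\rangle-b_i|\le1\text{ for all }i\le j\},\qquad A=I+\sum_{i\le j}a_ia_i^\top .$$
The cell is *admissible* if $j\le L$ and $P(\mathcal C)\ge\kappa^j$. For an admissible cell, write $Q=P(\cdot\mid\mathcal C)$ and fix a center $c\in\mathcal C$ with $|c-\mathbb E_Qx|\le1$. The *local coordinates* are
$$u=A^{1/2}(x-c).$$

Unless indicated otherwise, expectations and the norms $\|\cdot\|_p$ refer to $x\sim Q$ and independent standard Gaussian vectors $Z'$ and $G$.

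**Lemma 1 (Local tails).** *There is a constant $C_1\ge1$ with the following property. For every admissible cell, every seminorm $N\le\lambda|\cdot|$, every $p\ge1$, and every $s'\in[0,1]$,*
$$\|N(u+s'Z')\|_p\le C_1\big(\mathbb EN(G)+\lambda\sqrt{p+L}\big).$$
*In particular, every orthogonal projection $\Pi$ of rank $h$ satisfies*
$$\mathbb E|\Pi u|^2\le2C_1^2(h+2L).\tag{1}$$

To *refine* a cell is to intersect it with a slab $\{|\langle v,u\rangle-\xi|\le r\}$, where $|v|=1$. This appends the vector $a_{j+1}=A^{1/2}v/r$.

**Lemma 2 (Depth).** *If $\mathcal C$ arises from $\mathbb R^n$ by $j$ refinements and $P(\mathcal C)\ge\kappa^j$, then $j\le L/2$.*

### 3.2 Identification Results

Define
$$C_2=1+\frac{231C_1}\theta,\qquad s=\frac r{2+2C_2\sqrt{2/\theta}},\qquad\Omega=\frac{8k}s,\qquad R=e^{2k\Omega}.\tag{2}$$
Then $s\le1/10$ and $C_2s\le1/2$. A slab $\{|\langle w,u\rangle-\xi|\le s\}$ with $|w|=1$ is *heavy* if its $Q$-mass is at least $\theta$.

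Let $V=\operatorname{span}(a_1,\dots,a_j)$, and let $\Pi_\perp$ be the projection onto $V^\perp$. The learner adds its own noise and considers
$$U=u+sZ',\qquad S=s^{-1}\,\mathbb E[\Pi_\perp Z'\mid U].$$
Up to sign, $S$ is the score of $U$ along $V^\perp$.

**Lemma 3 (Few directions have a large score).** *If $\Pi$ projects onto an $h$-dimensional subspace of $V^\perp$, then $\mathbb E|\Pi S|^2\le4h+CL$.*

The coefficient of $h$ does not depend on $s$. By contrast, a heavy slab forces a score of order $1/s$. To state this, let
$$\chi(z)=\frac2\pi\int_0^z\frac{\sin^2y}{y^2}\,dy.$$

**Lemma 4 (Moment restriction).** *For a heavy slab with parameters $(w,\xi)$, the function $g(u)=\chi\big((\langle w,u\rangle-\xi)/(2s)\big)$ satisfies*
$$\mathbb E[S\,g(U)]=\nu\,\Pi_\perp w\quad\text{for some }\nu\ge\theta/(7s).$$

Together, these lemmas place the normal of every heavy slab close to one subspace of dimension at most $CL$. The next section computes such a subspace.

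## 4 Estimation and Learning

A procedure is *efficient* if, for any $\delta\in(0,1/2)$, it uses at most $(ne^L/\delta)^C$ operations and examples from $P$ and succeeds with probability at least $1-\delta$. The proofs for this section are in Appendix B.

**Lemma 5 (Heavy-tailed directions).** *For every even constant $p$, we can efficiently compute a subspace $H_1$ of dimension at most $4L^p$ such that*
$$\|\langle v,u\rangle\|_p\le6C_1\sqrt p\quad\text{for all unit }v\perp H_1.$$

Call $g$ *regular* if $g(u)=\Phi(\langle w_1,u\rangle,\dots,\langle w_k,u\rangle)$ for unit vectors $w_i$ and a smooth $\Phi$ satisfying $|\partial^\alpha\Phi|\le\Omega^{|\alpha|}$ for every multi-index $\alpha$.

Write $u_1$ and $u_2$ for the components of $u$ in $H_1$ and $H_1^\perp$. Using orthonormal bases of these subspaces, define the features
$$\varphi(u)=\big(u_1^{\otimes i}\otimes u_2^{\otimes l}\big)_{0\le i<m,\ 0\le l<t}.$$

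**Lemma 6 (Approximation).** *There are a constant $t$ and an integer $m\le C\sqrt L$ such that the following hold when $H_1$ is computed with $p=4t$. Let $\widetilde U$ be either $u$ or $U$.*

*(a) The dimension of $\varphi$ and the moment $\mathbb E|\varphi(\widetilde U)|^4$ are at most $(ne^L)^C$.*

*(b) For every regular $g$, there is $\beta$ with $|\beta|\le R$ and $\|g(\widetilde U)-\langle\beta,\varphi(\widetilde U)\rangle\|_2\le s$.*

We use these features in two regressions. The first has the label as its response.

**Proposition 1.** *If there is no heavy slab, we can efficiently compute $\psi:\mathbb R^n\to[-1,1]$ with $\mathbb E_Q[f\psi]\ge5/16$.*

The second has the added noise $Z'$ as its response and uses no labels.

**Proposition 2.** *If there is a heavy slab, we can efficiently compute a unit vector $v$ and a number $\xi'$ with $Q(|\langle v,u\rangle-\xi'|\le r)\ge\kappa$.*

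**Algorithm 1 (Weak learner).** Start with $\mathcal C=\mathbb R^n$ and repeat the following at most $L$ times, using fresh examples at each stage.

1. Compute a center $c$, the subspace $H_1$, and the features $\varphi$.
2. Run the procedure of Proposition 1 and estimate $\mathbb E_Q[f\psi]$ within $1/16$. If the estimate is at least $1/4$, return $\psi\mathbf 1_{\mathcal C}$.
3. Otherwise, run the procedure of Proposition 2 and refine $\mathcal C$ by the resulting slab.

## 5 Theoretical Analysis

The proofs for this section are in Appendix C.

**Theorem 1 (Weak learning).** *Under Assumption 1(a), let $P$ be $(q,e^{-L})$-smooth. Algorithm 1 efficiently returns a function with values in $[-1,1]$ whose correlation with $f$ under $P$ is at least $\kappa^L/8$.*

**Theorem 2 (Polynomial-time learning).** *Under Assumption 1, every Boolean function of $k$ halfspaces can be learned to error $\varepsilon$, with probability at least $1-\delta$, using time and sample size at most*
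$$\Big(\frac n{\sigma\varepsilon\delta}\Big)^{C},\qquad C=(2k/\tau)^{O(q)}.$$
*The algorithm uses only labeled examples from $D$ and the parameters $k,\tau,q,\sigma,\varepsilon,\delta$.*

Taking $q=\sigma=1$ answers the question in the introduction.

**Corollary 1.** *Under any $1$-sub-Gaussian distribution convolved with $N(0,\tau^2I)$, Boolean functions of $k$ halfspaces are learnable in time $(n/(\varepsilon\delta))^{\mathrm{poly}(k/\tau)}$.*

**Remark 1.** For statistical query algorithms, the exponent must grow with $k$ even under the Gaussian distribution (Diakonikolas et al. 2020). Our exponent also depends on $\tau$. Theorem 2 therefore does not resolve the distribution-free problem or its margin version.

## 6 Conclusions

For a fixed number of halfspaces and a fixed amount of smoothing, learning takes polynomial time under every sub-Gaussian distribution, even after unknown selection. Sub-Gaussianity limits the number of heavy-tailed directions. Smoothing limits both the number of directions with a large score and the number of refinements. None of these arguments requires estimating the underlying distribution.

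It would be interesting to allow subexponential tails or label noise, and to remove $\tau$ from the exponent.

# Appendices

## A Foundations and Proofs of Identification

### A.1 Preliminary Facts

**Comparison theorem** (Talagrand 2014; see Liaw et al. 2017 for the tail form). There is a universal $C_0$ such that, for every centered $K$-sub-Gaussian $Y$, every seminorm $N\le\lambda|\cdot|$, and every $y\ge0$,
$$\Pr\{N(Y)>C_0K(\mathbb EN(G)+\lambda y)\}\le2e^{-y^2}.\tag{3}$$
This is the majorizing measure bound for the process $\langle v,Y\rangle$ indexed by the dual ball of $N$.

**Entropy inequality.** For probability measures $\mathsf Q,\mathsf P$ and a function $g$, we have $\mathbb E_{\mathsf Q}g\le\mathrm{KL}(\mathsf Q\|\mathsf P)+\log\mathbb E_{\mathsf P}e^g$. Take $\mathsf P=N(0,I_h)$, and let $g$ be linear or equal to $|y|^2/4$. This gives
$$|\mathbb E_{\mathsf Q}y|^2\le2\,\mathrm{KL}(\mathsf Q\|\mathsf P),\qquad\mathbb E_{\mathsf Q}|y|^2\le4\,\mathrm{KL}(\mathsf Q\|\mathsf P)+2h.\tag{4}$$

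**The function $\chi$.** It is odd and increases from $-1$ to $1$. Moreover, $\chi'(z)=\frac1\pi\int_{-2}^2(1-|\omega|/2)e^{i\omega z}d\omega$. Hence
$$|\chi^{(i)}|\le2^i\ \ (i\ge0),\qquad\chi'\ge0.45\text{ on }[-1,1],\qquad1-\chi(z)\le\frac2{3z}\ \ (z>0).\tag{5}$$

**Smoothness of $Q$.** Put $\Lambda=L(1+\log(1/\kappa))$. On an admissible cell,
$$Q(E)\le e^\Lambda\pi(E)^{1/q}.\tag{6}$$
Let $\rho=dQ/d\pi$. Markov's inequality under $\pi$ and (6) give $Q(\log\rho>y)\le e^{\Lambda-y/q}$. Integrating,
$$\mathrm{KL}(Q\|\pi)\le\Lambda':=q(\Lambda+1)\le CL.\tag{7}$$

### A.2 Proof of Lemma 1

Let $Y=A^{-1/2}(x-\mu)$. Since $A\succeq I$, this vector is centered and $K$-sub-Gaussian under $\pi$. Let $T$ be the smallest $y\ge0$ with $N(Y)\le C_0K(\mathbb EN(G)+\lambda y)$.

By (3) and (6), $Q(T>y)\le e^{\Lambda+1-y^2/q}$. Thus $T^2/q-\Lambda-1$ is stochastically dominated by a standard exponential variable, whose $L^p$ norm is at most $p$. It follows that $\|T\|_p^2\le q(\Lambda+1+p)$, and so
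$$\|N(Y)\|_p\le C\big(\mathbb EN(G)+\lambda\sqrt{p+L}\big).\tag{8}$$

The same bound holds for $x-\mu$ and for $s'Z'$. Applying it to the seminorms $|\langle v,\cdot\rangle|$ gives $|c-\mu|\le C\sqrt L$.

Since $u=A^{-1/2}A(x-c)$, we have
$$u=Y+A^{-1/2}(\mu-c)+A^{-1/2}\sum_{i\le j}a_i\langle a_i,x-c\rangle .$$
Both $x$ and $c$ lie in $\mathcal C$, so $|\langle a_i,x-c\rangle|\le2$. The matrix $A^{-1/2}[a_1,\dots,a_j]$ has operator norm at most one. Hence $|u-Y|\le C\sqrt L+2\sqrt j\le C\sqrt L$.

The triangle inequality and (8) prove the first claim. Taking $N=|\Pi\cdot|$, $p=2$, and $s'=0$ gives (1). **Q.E.D.**

### A.3 Proof of Lemma 2

Each refinement multiplies $\det A$ by $1+a_{j+1}^\top A^{-1}a_{j+1}=1+r^{-2}$. Conditioning on $X_0$ and computing the Gaussian integral in $Z$ gives
$$\pi(\mathcal C)\le e^{j/2}\,\mathbb E_\pi\exp\Big(-\frac12\sum_{i\le j}(\langle a_i,x\rangle-b_i)^2\Big)\le e^{j/2}(\det A)^{-1/2}\le(\sqrt e\,r)^j.$$
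Therefore $\kappa^j\le P(\mathcal C)\le e^L(\sqrt e\,r)^{j/q}=e^{L-2j}\kappa^j$. **Q.E.D.**

### A.4 Proof of Lemma 3

Under a reference law, let $X_0,Z,Z'$ be independent. Tilt this law by the density $\rho(X_0+Z)$. Under the tilted law, $x=X_0+Z$ has distribution $Q$, and $Z'$ remains an independent standard Gaussian. By (7), the relative entropy between the two laws is at most $\Lambda'$.

Define
$$Y'=\frac{\Pi_\perp(Z+sZ')}{\sqrt{1+s^2}},\qquad Y''=\frac{\Pi_\perp(Z'-sZ)}{\sqrt{1+s^2}},\qquad\mathcal G=(X_0,\Pi_VZ,\Pi_VZ',Y').$$
Under the reference law, $Y'$ and $Y''$ are standard Gaussian on $V^\perp$, and $Y''$ is independent of $\mathcal G$. The chain rule for relative entropy and (4) therefore give, under the tilted law,
$$\mathbb E\big|\mathbb E[Y''\mid\mathcal G]\big|^2\le2\Lambda',\qquad\mathbb E|\Pi Y'|^2\le4\Lambda'+2h.$$

The matrix $A^{1/2}$ preserves $V$ and is the identity on $V^\perp$. Thus $U$ is a function of $\mathcal G$. Since $\Pi_\perp Z'=(sY'+Y'')/\sqrt{1+s^2}$,
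$$S=(1+s^2)^{-1/2}\,\mathbb E\big[\,Y'+s^{-1}\mathbb E[Y''\mid\mathcal G]\ \big|\ U\big].$$
Jensen's inequality yields $\mathbb E|\Pi S|^2\le2(4\Lambda'+2h)+4\Lambda'/s^2\le4h+CL$. **Q.E.D.**

### A.5 Proof of Lemma 4

Gaussian integration by parts in $Z'$ gives
$$\mathbb E[Sg(U)]=\Pi_\perp\mathbb E\nabla g(U)=\nu\,\Pi_\perp w,\qquad\nu=\frac1{2s}\,\mathbb E\chi'\Big(\frac{\langle w,U\rangle-\xi}{2s}\Big).$$
With probability at least $0.68\,\theta$, the point $u$ lies in the slab and $|\langle w,Z'\rangle|\le1$. On that event the argument of $\chi'$ lies in $[-1,1]$. Since $\chi'\ge0$, (5) gives $\nu\ge0.68\cdot0.45\,\theta/(2s)\ge\theta/(7s)$. **Q.E.D.**

## B Proofs for Estimation and Learning

One draw from $Q$ costs at most $\kappa^{-L}$ draws from $P$ in expectation. Each vector, matrix, or tensor estimated below has dimension and second moment at most $(ne^L)^C$. By Chebyshev's inequality, sample averages therefore estimate them efficiently to Frobenius error $e^{-C}$. In particular, a sample average provides the center $c$, which lies in $\mathcal C$ by convexity.

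### B.1 Proof of Lemma 5

**Step 1: Associate a seminorm with each relaxed direction.** A *pseudo-expectation* is a linear functional $\widetilde{\mathbb E}$ on homogeneous polynomials of degree $p$ in $w$ that is nonnegative on squares and satisfies $\widetilde{\mathbb E}|w|^p=1$. Evaluation at a unit vector is an example. Put
$$W=\widetilde{\mathbb E}\big[|w|^{p-2}ww^\top\big],\qquad N(v)=\big(\widetilde{\mathbb E}\langle w,v\rangle^p\big)^{1/p}.$$
The matrix $W$ is positive semidefinite with trace one.

The Hessian of $N^p$ at $v$ is $p(p-1)\widetilde{\mathbb E}[\langle w,v\rangle^{p-2}ww^\top]\succeq0$. Hence $N$ is the gauge of a symmetric convex set and is a seminorm. Because $|v|^2|w|^2-\langle w,v\rangle^2$ is a sum of squares and $\mathbb E\langle w,G\rangle^p=(p-1)!!\,|w|^p$, we have
$$N(v)^p\le|v|^{p-2}v^\top Wv,\qquad\mathbb EN(G)\le((p-1)!!)^{1/p}\le\sqrt p.\tag{9}$$

Call $\mathbb EN(u)^p$ the *value* of $\widetilde{\mathbb E}$, and set $B=3C_1\sqrt p$. By (9) and Lemma 1 with $\lambda=L^{-1/2}$,
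$$\|W\|_{\rm op}\le L^{-p/2}\quad\Longrightarrow\quad\text{the value is at most }B^p.\tag{10}$$

**Step 2: Construct the subspace.** The square flattening of $\widetilde{\mathbb E}w^{\otimes p}$ is positive semidefinite with trace one, so its Frobenius norm is at most one. An estimate of $\mathbb Eu^{\otimes p}$ with Frobenius error at most one therefore estimates all values within one.

Start with $H=\{0\}$ and put $T=2L^{p/2}$. In each round, find a pseudo-expectation in variables $w\in H^\perp$ whose estimated value is within one of the maximum. This is a bounded semidefinite program of size at most $(n+1)^{Cp}$.

Stop if $H^\perp=\{0\}$ or if this estimated value is at most $B^p+1$. Otherwise, add to $H$ all eigenvectors of $W$ with eigenvalue at least $1/T$. There are at most $T$ of them.

On stopping, every unit $v\perp H$ satisfies $\mathbb E\langle v,u\rangle^p\le B^p+3\le(2B)^p$, as required.

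**Step 3: Bound the number of rounds.** Suppose $T$ rounds pass without stopping. Regard the pseudo-expectations as functionals on polynomials over $\mathbb R^n$, by restriction, and average them. The average has value greater than $B^p$.

Split each round's matrix $W$ at the eigenvalue $1/T$. The large parts have norm at most one and lie in mutually orthogonal subspaces. The small parts have norm at most $1/T$. Hence the averaged matrix has norm at most $2/T=L^{-p/2}$, contradicting (10).

Thus the procedure stops, and $H_1=H$ has dimension at most $T^2=4L^p$. **Q.E.D.**

### B.2 Proof of Lemma 6

We first prove (b). Set
$$a=\Omega\sum_{i\le k}|\langle w_i,\widetilde U_1\rangle|,\qquad b=\Omega\sum_{i\le k}|\langle w_i,\widetilde U_2\rangle|.$$
The function $(y,z)\mapsto g(y\widetilde U_1+z\widetilde U_2)$ has its derivative of order $(i,l)$ bounded by $a^ib^l$. Expand it about zero to degree $t-1$ in $z$, and then expand each coefficient to degree $m-1$ in $y$.

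At $y=z=1$, the result has the form $\langle\beta,\varphi(\widetilde U)\rangle$. The $(i,l)$ block of $\beta$ has norm at most $(k\Omega)^{i+l}/(i!\,l!)$, so $|\beta|\le R$. The remainder is at most
$$\frac{b^t}{t!}+\frac{a^m}{m!}\sum_{l<t}\frac{b^l}{l!}.\tag{11}$$

Lemma 5 and the Gaussian moment bound give $\|b\|_{4t}\le14C_1k\Omega\sqrt t$. The first term of (11) therefore has $L^2$ norm at most $(14eC_1k\Omega/\sqrt t)^t$. Choose the constant $t$ so that this is at most $s/2$.

The sum over $l$ has $L^4$ norm at most $\exp(\|b\|_{4t})\le e^C$. By Lemma 1,
$$\|a^m/m!\|_4\le\big(C\sqrt{m+L}/m\big)^m.$$
Take $m=\lceil C'\sqrt L\rceil$ for a sufficiently large constant $C'$. The last bound is then at most $2^{-m}$. By Hölder's inequality, the second term of (11) has $L^2$ norm at most $s/2$.

For (a), let $d=\dim H_1\le4L^{4t}$. The number of features is at most $mt(d+1)^m(n+1)^t$, and
$$|\varphi(\widetilde U)|\le mt(1+|\widetilde U_1|)^m(1+|\widetilde U|)^t.$$
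Lemma 1 bounds the $L^{8m}$ norm of $|\widetilde U_1|$ by $C\sqrt{d+m+L}$ and the $L^{8t}$ norm of $|\widetilde U|$ by $C\sqrt{n+L}$. Both claims now follow from the Cauchy–Schwarz inequality and
$$m\log(d+m+L)\le C\sqrt L\log L\le CL.$$
**Q.E.D.**

### B.3 Proof of Proposition 1

Normalize the target's affine forms in local coordinates as $\ell_i=\langle w_i,u\rangle-\xi_i$ with $|w_i|=1$. Let $\bar F$ be the multilinear extension of $F$. This extension and all its mixed partial derivatives are bounded by one on $[-1,1]^k$. By (5), the function
$$g=\bar F\big(\chi(4k\ell_1/s),\dots,\chi(4k\ell_k/s)\big)$$
is regular.

Outside the slabs $\{|\ell_i|\le s\}$, each argument of $\bar F$ is within $1/(6k)$ of $\operatorname{sgn}\ell_i$. Hence $|f-g|\le1/6$ there. None of the slabs is heavy, so
$$\mathbb E(f-g)^2\le1/36+4k\theta<0.16.$$
By Lemma 6 and $s\le1/10$, some $\beta$ with $|\beta|\le R$ has $\mathbb E(f-\langle\beta,\varphi(u)\rangle)^2\le1/4$.

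Estimate $\mathbb E\varphi\varphi^\top$ and $\mathbb Ef\varphi$ within $R^{-2}/100$. Minimize the empirical squared loss over $|\beta|\le R$ to accuracy $1/100$. The resulting polynomial has population loss at most $3/8$.

Clip this polynomial to $[-1,1]$ and call the result $\psi$. Clipping does not increase the loss. Therefore $1-2\mathbb E[f\psi]\le3/8$. **Q.E.D.**

### B.4 Proof of Proposition 2

Let $(w,\xi)$ describe a heavy slab.

**Step 1: Estimate the directions with a large score.** Write $\varphi=\varphi(U)$, and define
$$\Sigma=\mathbb E\varphi\varphi^\top,\qquad M=s^{-1}\mathbb E[\Pi_\perp Z'\varphi^\top]=\mathbb E[S\varphi^\top].$$
Put $\zeta=R^{-2}$. Compute sample averages $\widehat\Sigma$ and $\widehat M$ with Frobenius errors at most $\zeta/2$, and set
$$\Gamma=\widehat\Sigma+\zeta I,\qquad J=\widehat M\Gamma^{-1}\widehat M^\top .$$
Equivalently, $v^\top Jv=\max_\beta\{2v^\top\widehat M\beta-\beta^\top\Gamma\beta\}$. We have
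$$\Sigma+\tfrac\zeta2I\preceq\Gamma\preceq\Sigma+\tfrac{3\zeta}2I.$$

Let $H_2\subseteq V^\perp$ be spanned by the eigenvectors of $J$ with eigenvalue above $16$. Denote its dimension by $h_2$ and its projection by $\Pi$. For every $v$, the Cauchy–Schwarz inequality gives
$$|\Gamma^{-1/2}M^\top v|=\sup_{\beta\ne0}\frac{\mathbb E[\langle v,S\rangle\langle\beta,\varphi\rangle]}{\sqrt{\beta^\top\Gamma\beta}}\le\|\langle v,S\rangle\|_2.$$
Summing the squares over an orthonormal basis of $H_2$ and applying Lemma 3,
$$4\sqrt{h_2}\le\|\Pi\widehat M\Gamma^{-1/2}\|_F\le(\mathbb E|\Pi S|^2)^{1/2}+1\le2\sqrt{h_2}+C\sqrt L.$$
Thus $h_2\le CL$.

**Step 2: Locate the normal.** The function $g$ of Lemma 4 is regular by (5). Let $\beta$ be its approximating vector from Lemma 6. Then $\beta^\top\Sigma\beta\le(1+s)^2\le4$ and $\zeta|\beta|^2\le1$. For every unit $v\perp V+H_2$,
$$|v^\top M\beta|\le\sqrt{v^\top Jv}\,\sqrt{\beta^\top\Gamma\beta}+\zeta|\beta|/2\le4\sqrt{5.5}+1/2<10.$$

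Also $\|\langle v,S\rangle\|_2\le1/s$. Replacing $\langle\beta,\varphi\rangle$ by $g(U)$ therefore changes this moment by at most one. Lemma 4 now gives $\nu|\langle v,w\rangle|\le11$, so
$$|\langle v,w\rangle|\le77s/\theta.\tag{12}$$

**Step 3: Control the variance of the error.** Estimate $\mathbb Euu^\top$ within one in operator norm. Let $H_3$ be spanned by the eigenvectors of the estimate with eigenvalue above $4C_1^2+1$. By (1), $\dim H_3\le2L$.

Define $\|z\|_*^2=|z|^2+\mathbb E\langle z,u\rangle^2$. For $z\perp H_3$, we have $\|z\|_*^2\le(4C_1^2+3)|z|^2\le9C_1^2|z|^2$.

Put $H=V+H_2+H_3$ and $h=\dim H$. By (12),
$$\|w-\Pi_Hw\|_*\le231C_1s/\theta.$$
By (1), there is a constant $C_3$ with $h+\mathbb E|\Pi_Hu|^2\le C_3L$.

**Step 4: Search a lattice.** Identify $H$ with $\mathbb R^h$ and put $\Delta=s/\sqrt{C_3L}$. Round the coordinates of $\Pi_Hw$ independently and without bias to adjacent points of $\Delta\mathbb Z$. The expected squared rounding error in $\|\cdot\|_*$ is at most $\Delta^2C_3L/4\le s^2$.

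Hence some $z\in\Delta\mathbb Z^h$ satisfies $\|z-w\|_*\le C_2s$. In particular, $1/2\le|z|\le2$. The number of lattice points of norm at most two is at most
$$e^{4/\Delta^2}\sum_{y\in\mathbb Z^h}e^{-|y|^2}\le e^{4/\Delta^2}2^h\le e^{CL}.$$
They can be listed by depth-first search.

By Markov's inequality, $|\langle z-w,u\rangle|\le C_2s\sqrt{2/\theta}$ except with probability $\theta/2$. The choice of $s$ in (2) then gives
$$Q\big(|\langle z,u\rangle-\xi|\le r/2\big)\ge\theta/2.$$
So some slab of half-width $r$ with normal $z/|z|$ has mass at least $\theta/2$.

Draw enough examples to estimate all interval probabilities, along all listed nonzero directions, within $\theta/8$. The Dvoretzky–Kiefer–Wolfowitz inequality and a union bound show that this is efficient. Among these directions, return the slab of half-width $r$ with the largest empirical mass. Its true mass is at least $\theta/4=\kappa$. **Q.E.D.**

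## C Proofs of the Learning Guarantees

### C.1 Proof of Theorem 1

Divide the failure probability among the at most $CL$ subroutine calls, and suppose that all succeed. The initial cell is admissible.

If the algorithm does not return at an admissible cell, then $\mathbb E_Q[f\psi]<5/16$. Proposition 1 implies that a heavy slab exists. Proposition 2 then gives a refinement that retains at least a fraction $\kappa$ of the mass. By Lemma 2, the new cell has depth at most $L/2$, so it is admissible.

The algorithm must therefore return at some depth $j\le L/2$. At that point $\mathbb E_Q[f\psi]\ge3/16$, and
$$\mathbb E_P[f\psi\mathbf 1_{\mathcal C}]\ge\tfrac3{16}\kappa^j\ge\kappa^L/8.$$
**Q.E.D.**

### C.2 Proof of Theorem 2

We boost by fitting residuals, as in Trevisan et al. (2009). Set
$$L=\lceil\log(4/(\sigma\varepsilon))\rceil,\qquad\alpha=\varepsilon\kappa^L/16,\qquad\Psi_0=0.$$
Given $\Psi_i:\mathbb R^n\to[-1,1]$, define the weight $\omega_i=(1-f\Psi_i)/2\in[0,1]$ and its mean $z_i=\mathbb E_D\omega_i$. Estimate $z_i$ within $\varepsilon/8$.

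If the estimate is at most $3\varepsilon/8$, return $\operatorname{sgn}\Psi_i$. Since $\omega_i\ge1/2$ at every misclassified point, the error is at most $2z_i\le\varepsilon$.

Otherwise $z_i\ge\varepsilon/4$. The distribution $P=\omega_iD/z_i$ is then $(q,e^{-L})$-smooth, and labeled examples from it can be drawn by rejection. Let $\psi_i$ be the output of Algorithm 1 on $P$. Since $f-\Psi_i=2\omega_if$, Theorem 1 gives
$$\mathbb E_D[(f-\Psi_i)\psi_i]=2z_i\,\mathbb E_P[f\psi_i]\ge\alpha.$$

Let $\Psi_{i+1}$ be $\Psi_i+\alpha\psi_i$ clipped to $[-1,1]$. Then
$$\mathbb E_D(f-\Psi_{i+1})^2\le\mathbb E_D(f-\Psi_i)^2-\alpha^2.$$
The initial loss is one, so there are at most $\alpha^{-2}\le(\sigma\varepsilon)^{-C}$ updates.

Divide the failure probability $\delta$ equally among these rounds and the final test. Each round, including all evaluations of $\Psi_i$, uses at most $(n/(\sigma\varepsilon\delta))^C$ operations and examples. Summing over the rounds proves the theorem. **Q.E.D.**
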